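\documentclass{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}{Definition}
\newtheorem{example}{Example}

\newcommand{\Sing}{\operatorname{Sing}}
\newcommand{\codim}{\operatorname{codim}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\ch}{\operatorname{ch}}
\renewcommand{\O}{{\mathcal O}}
\newcommand{\E}{{\mathcal E}}
\newcommand{\G}{{\mathcal G}}
\newcommand{\K}{{\mathcal K}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\m}{{\mathfrak m}}
\newcommand{\p}{{\mathbb P}}
\newcommand{\A}{{\mathbb A}}
\newcommand{\C}{{\mathbb C}}

\begin{document}

\title[Jumping fibers of extremal contractions]{Jumping fibers of extremal contractions between smooth varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
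\maketitle

\section*{Introduction}

Let $\psi:M\to Y$ be an elementary Fano--Mori contraction between smooth complex varieties, and let $n=\dim Y$. When $\psi$ is birational, it contracts an irreducible divisor onto a subvariety $Z\subset Y$, its {\it center}. For $n\leq 3$ the center is smooth and $\psi$ is its blow-up, by Mori's classification \cite{Mo}.

From dimension four on, the center can be singular and the dimension of the fibers can jump. Andreatta and Wi\'sniewski \cite{AW2} described the jumping fibers for $n=4$. Alzati and Russo \cite{AR} obtained many examples, birational and of fiber type, from Cremona transformations and congruences of multisecant lines, and they pointed out the absence of a general theory. In arbitrary dimension, a birational $\psi$ is known to be a smooth blow-up if its fibers have dimension at most one \cite{Da}, if $Z$ is smooth (\cite{ESB}, see also \cite{GK}), or if all the nontrivial fibers have the same dimension \cite{AW1}. These criteria do not say when a jump is possible, nor how large it must be. We prove three theorems on these questions, valid in every dimension.

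The first one, theorem \ref{gap}, applies to every birational $\psi$ as above.

\begin{quote}
{\it Let $c=\codim Z$. Near each point of $Z$, either $\psi$ is a blow-up with smooth center, with fiber $\p^{c-1}$, or the fiber over that point has dimension at least $2c-2$. The second case occurs only in codimension at least $2c$ in $Y$. In particular, if $\dim Z<n/2$, then $Z$ is smooth and $\psi$ is its blow-up.}
\end{quote}

All these bounds are sharp for every $c$, see examples \ref{grass} and \ref{node}.

In section 3 we determine the local structure of the contractions with linear fibers, that is, those of the form $\p(\E)\to Y$ with $\E$ a coherent sheaf. In the fiber type case these were studied by Ballico and Wi\'sniewski \cite{BW}. There are only three models: the determinantal construction used in \cite{AR}, the blow-up of a smooth subvariety, and the blow-up of a Pfaffian subscheme of codimension three, see theorem \ref{local}. Thus every such contraction of fiber type is determinantal, and linear fibers never jump over a center of codimension at least four.

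In sections 5 and 6 we use this to classify the smooth varieties of Picard number two in $\p^a\times\p^b$ whose two projections are contractions with linear fibers. They are complete intersections, graphs of linear projections, graphs of Pfaffian maps, or graphs of the four Cremona transformations defined by the Severi varieties, see theorem \ref{global}. The base loci are allowed to be singular. This is an analogue, with jumping fibers, of Sato's theorem on varieties with two projective bundle structures over projective spaces \cite{Sat}. It also gives the list of special Cremona transformations with special inverse, corollary \ref{bispecial}. The latter were classified in \cite{ESB} in type $(2,2)$ and in codimension two, and in \cite{Sar} when the two base loci have different dimensions.

Our proofs use characteristic zero. We do not classify non-linear jumping fibers, such as the quadrics in the contraction of Semple and Tyrrell studied in \cite{AR}. To these only the first theorem applies.

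\section{Definitions and preliminary results}

Varieties are irreducible and defined over $\C$. Fibers carry their scheme structure, and $\p(\E)=\operatorname{Proj}\operatorname{Sym}\E$.

\begin{Definition}
An {\it elementary birational contraction} is a projective birational morphism $\psi:M\to Y$ between smooth varieties whose exceptional locus is an irreducible divisor $E$. Its {\it center} is $Z=\psi(E)$, with the reduced structure.
\end{Definition}

Since $Y$ is locally factorial, irreducibility of $E$ is equivalent to the relative Picard number being one. The divisor $-E$ is then $\psi$-ample, and $\psi^{-1}(Z)=E$ as sets.

\begin{Definition}
Let $M\subset Y\times\p^N$ be a smooth closed subvariety mapping onto the smooth variety $Y$. The projection $\psi:M\to Y$ is {\it linear} if, locally on $Y$, the scheme $M$ is defined by equations which are linear in the coordinates of $\p^N$. Equivalently, $M$ is locally $\p(\E)$ for a coherent quotient $\E$ of $\O_Y^{N+1}$.
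\end{Definition}

For a divisorial valuation $v$ of the function field of a smooth variety $M$, let $A_M(v)$ be its log discrepancy, that is, one plus its discrepancy. The next lemma is standard, see \cite{KM}, lemmas 2.29 and 2.45.

\begin{Lemma}\label{discr}
If the center of $v$ on $M$ is $W$, then $A_M(v)\geq\codim W$, with equality if and only if $v=\ord_W$.
\end{Lemma}

We shall also use the following remark; compare \cite{AW2}, (5.5).

\begin{Lemma}\label{onto}
Let $\psi:M\to Y$ be a proper surjective morphism of smooth varieties, let $y\in Y$ have maximal ideal $\m$, and suppose that $F=\psi^{-1}(y)$ is smooth. Then the surjection $(\m/\m^2)\otimes\O_F\to N^*_{F/M}$ defines a surjective morphism $\p(N^*_{F/M})\to\p(\m/\m^2)$. In particular $\m/\m^2\to H^0(N^*_{F/M})$ is injective.
\end{Lemma}

\begin{proof}
The ideal of $F$ is $\m\O_M$, so $\psi$ lifts to a morphism $Bl_FM\to Bl_yY$. This is proper and dominant, hence surjective. The map in the statement is its restriction over the exceptional divisor.
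\end{proof}

We recall three theorems. A bundle on $\p^k$ is {\it uniform} if it has the same splitting type on all lines.

\begin{Theorem}[Van de Ven, Sato, Elencwajg--Hirschowitz--Schneider, see \cite{EHS}]\label{uniform}
A uniform bundle of rank at most $k$ on $\p^k$ is a direct sum of line bundles, a twist of $T_{\p^k}$, or a twist of $\Omega_{\p^k}$.
\end{Theorem}

\begin{Theorem}[\cite{BE}]\label{BE}
Let $I$ be an ideal of height three in a regular local ring $R$, with $R/I$ Gorenstein. Then $I$ has a minimal presentation by an alternating matrix of odd size, whose submaximal Pfaffians generate $I$.
\end{Theorem}

A Cremona transformation is {\it special} if its base scheme is smooth and irreducible. It has {\it type} $(d,d')$ if it is given by forms of degree $d$ and its inverse by forms of degree $d'$.

\begin{Theorem}[\cite{ESB}, theorem 2.6]\label{severi}
The base loci of the special Cremona transformations of type $(2,2)$ are the four Severi varieties, in $\p^5$, $\p^8$, $\p^{14}$ and $\p^{26}$.
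\end{Theorem}

\section{The gap in the dimension of the fibers}

Let $\psi:M\to Y$ be an elementary birational contraction, with $n=\dim Y$ and $c=\codim Z$. For $y\in Z$ put $F_y=\psi^{-1}(y)$. The order of vanishing at $y$ is a divisorial valuation $\ord_y$ of $\C(Y)=\C(M)$. Its center $W_y$ on $M$ is contained in $F_y\subset E$. Hence its value $\mu(y)$ on a local equation of $E$ at the generic point of $W_y$ is a positive integer.

\begin{Theorem}\label{gap}
With this notation the following hold.
\begin{enumerate}
\item[(i)] $\dim F_y\geq\mu(y)(c-1)$, with equality if $F_y$ is smooth.
\item[(ii)] If $\mu(y)=1$, in particular if $\dim F_y<2c-2$, then $Z$ is smooth at $y$ and $\psi$ is the blow-up of $Z$ over a neighborhood of $y$.
\item[(iii)] $\Sing Z$ has codimension at least $2c$ in $Y$. If $\dim Z<n/2$, then $Z$ is smooth and $M=Bl_ZY$.
\end{enumerate}
\end{Theorem}

We divide the proof into two lemmas. Let $I$ be the ideal of $Z$. Its symbolic power $I^{(m)}$ consists of the functions vanishing to order at least $m$ at the generic point of $Z$.

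\begin{Lemma}\label{inequality}
Part {\rm (i)} of the theorem holds, and $\psi_*\O_M(-mE)=I^{(m)}$ for all $m\geq 0$. Over $Y\setminus\Sing Z$ the morphism $\psi$ is the blow-up of $Z$.
\end{Lemma}

\begin{proof}
Write $K_M=\psi^*K_Y+aE$. By lemma \ref{discr},
$$n=A_Y(\ord_y)=A_M(\ord_y)+a\mu(y)\geq n-\dim W_y+a\mu(y).$$
Therefore
\begin{equation}\label{basic}
\dim F_y\geq\dim W_y\geq a\mu(y).
\end{equation}
For general $y\in Z$ we have $\dim F_y=c-1$, so $A_Y(\ord_E)=a+1\leq c$. Lemma \ref{discr} now gives $a=c-1$ and $\ord_E=\ord_Z$. This proves the inequality in (i) and the formula for $\psi_*\O_M(-mE)$.

Since $-E$ is $\psi$-ample, $M=\operatorname{Proj}\bigoplus I^{(m)}$. Off $\Sing Z$ we have $I^{(m)}=I^m$, which gives the last assertion (this is \cite{ESB}, theorem 1.1).

Suppose that $F_y$ is smooth. It is connected, so the exceptional divisor of $Bl_{F_y}M$ is irreducible. By lemma \ref{onto}, the birational morphism $Bl_{F_y}M\to Bl_yY$ maps it onto the exceptional divisor over $y$. Hence $\ord_y=\ord_{F_y}$, and equality holds in \eqref{basic}.
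\end{proof}

\begin{Lemma}\label{muone}
If $\mu(y)=1$, then $Z$ is smooth at $y$.
\end{Lemma}

\begin{proof}
We replace $Y$ by a small affine neighborhood $\operatorname{Spec}R$ of $y$. For $m$ large $I^{(m)}\O_M=\O_M(-mE)$, so some $g\in I^{(m)}$ has order exactly $m$ at $y$. Derivations send $I^{(j)}$ into $I^{(j-1)}$. A suitable partial derivative of $g$ of order $m-1$ is therefore an element $t\in I$ of order one at $y$. Thus $Z$ lies on the smooth hypersurface $Y_0=\operatorname{Spec}R_0$, where $R_0=R/(t)$. Let $J\subset R_0$ be its ideal.

The divisor $D=\psi^*Y_0-E$ is effective and $\psi$-ample. Its complement in $M$ is a smooth affine variety, with coordinate ring
$$B=\bigcup_{m\geq 0}H^0(M,\O_M(mD))=\bigcup_{m\geq 0}t^{-m}I^{(m)}.$$
The same formula, applied to $Z\times\{0\}\subset Y_0\times\A^1$, defines the graded ring
$$B'=\bigoplus_{i\in\mathbb Z}J^{(-i)}t^i\subset R_0[t,t^{-1}],$$
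where $J^{(j)}=R_0$ for $j\leq 0$.

These two rings agree \'etale locally. Indeed, choose $x:Y\to\A^{n-1}$ such that $(x,t)$ is \'etale. Then $Y\times_{\A^{n-1}}Y_0$ is \'etale over both $Y$ and $Y_0\times\A^1$. Near $(y,y)$ its divisor $t=0$ is the diagonal copy of $Y_0$, so the two inverse images of $Z$ coincide there. Symbolic powers of reduced subschemes commute with \'etale base change. Hence $B$ and $B'$ have the same pull-back to a neighborhood of $(y,y)$.

Let $\mathfrak a\subset B'$ be the ideal generated by the homogeneous elements of nonzero degree. Its part of degree zero is $\sum_{i>0}J^{(i)}=J$, so
$$B'/\mathfrak a=R_0/J.$$
Let $\mathfrak n\supset\mathfrak a$ be the maximal ideal corresponding to $y\in Z$. It is homogeneous and lies over $(y,0)$. By faithfully flat descent from $B$, the local ring $B'_{\mathfrak n}$ is Noetherian and regular.

We finish with the usual argument for the smoothness of the fixed scheme of a torus action \cite{Iv}. Choose a regular system of parameters of $B'_{\mathfrak n}$ consisting of homogeneous elements. Modulo any power of $\mathfrak n$, a homogeneous element of degree $i\neq 0$ is a linear combination of monomials of degree $i$ in the parameters. Each such monomial involves a parameter of nonzero degree. By Krull's intersection theorem, $\mathfrak aB'_{\mathfrak n}$ is generated by the parameters of nonzero degree. So $\O_{Z,y}=B'_{\mathfrak n}/\mathfrak aB'_{\mathfrak n}$ is regular.
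\end{proof}

\begin{proof}[Proof of theorem \ref{gap}]
Parts (i) and (ii) follow from the two lemmas. The fibers over $\Sing Z$ thus have dimension at least $2c-2$. Since $\psi^{-1}(\Sing Z)$ is a proper closed subset of $E$, we get $\dim\Sing Z+2c-2\leq n-2$ whenever $\Sing Z\neq\emptyset$. Finally, $\dim Z<n/2$ means $n<2c$.
\end{proof}

\begin{example}\label{grass}
{\it Every multiple of $c-1$ is the dimension of a fiber.} Let $Y=\operatorname{Hom}(\C^{\mu+c-1},\C^\mu)$. Let $M$ be the variety of pairs $(A,U)$, where $A\in Y$ and $U\subset\ker A$ is a subspace of dimension $c-1$. It is a vector bundle over a Grassmannian, and $M\to Y$ is birational. The exceptional divisor is defined by the determinant of $\C^{\mu+c-1}/U\to\C^\mu$, so it is irreducible. The center consists of the non-surjective maps and has codimension $c$. The fiber over $0$ is the Grassmannian, of dimension $\mu(c-1)$.
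\end{example}

\begin{example}\label{node}
{\it A singular center of dimension $n/2$.} Let $Z\subset\p^{2c}$, $c\geq2$, be a general projection of a smooth $c$-fold which acquires double points. At such a point the ideal of $Z$ is analytically $(u_1,\ldots,u_c)\cdot(v_1,\ldots,v_c)$. Hence $Bl_Z\p^{2c}$ is locally $Bl_0\C^c\times Bl_0\C^c$. It is smooth, its exceptional divisor is irreducible, and its fibers over the double points are $\p^{c-1}\times\p^{c-1}$.
\end{example}

\section{Linear contractions are determinantal, Pfaffian or smooth blow-ups}

The idea of looking for a uniform bundle on a linear fiber goes back to \cite{Ein} and \cite{BW}. Here we apply it to the conormal bundle of $M$ in $Y\times\p^k$, whose rank never exceeds $k$.

\begin{Theorem}\label{local}
Let $\psi:M=\p(\E)\to Y$ be linear, with general fiber $\p^f$, and let $F=\p^k$ be the fiber over $y\in Y$. After shrinking $Y$ around $y$, we have $M\subset Y\times\p^k$ and one of the following holds.
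\begin{enumerate}
\item[(D)] $M$ is the complete intersection of $k-f$ hypersurfaces which are linear in the coordinates of $\p^k$. Moreover $\E=\psi_*\O_M(1)$ has a resolution $0\to\O^{k-f}\to\O^{k+1}\to\E\to 0$.
\item[(B)] $f=0$, $k\geq 2$, and $\psi$ is the blow-up of a smooth subvariety of codimension $k+1$.
\item[(P)] $f=0$, $k\geq 4$ is even, and $M$ is defined by $A\mathbf x=0$ for an alternating matrix $A$ of size $k+1$ on $Y$. The submaximal Pfaffians of $A$ define a Gorenstein subscheme of codimension three, and $\psi$ is its blow-up.
\end{enumerate}
The degree of $-K_M$ on a line of $F$ is $f+1$, $k$ and $2$, respectively.
\end{Theorem}

\begin{proof}
Let $R=\O_{Y,y}$ and $n=\dim Y$. A minimal presentation $R^m\to R^{k+1}\to\E_y\to 0$ realizes $M$ in $Y\times\p^k$ as the zero scheme of $m$ linear equations, with $F=\{y\}\times\p^k$. Let $\K$ be the restriction to $F$ of the conormal bundle of $M$. It has rank $k-f$, it is a quotient of $\O_F(-1)^m$, and there is an exact sequence of vector bundles
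\begin{equation}\label{conormal}
0\to\K\to(\m/\m^2)\otimes\O_F\to N^*_{F/M}\to 0.
\end{equation}
On every line the summands of $\K$ therefore have degree $0$ or $-1$, so $\K$ is uniform. By lemma \ref{onto}, $H^0(\K)=0$. Theorem \ref{uniform} leaves three possibilities:
$$\K=\O(-1)^{k-f},\qquad\K=\Omega(1)\ \ (k\geq 2),\qquad\K=T(-2)\ \ (k\geq 3).$$
In the last two $f=0$. By adjunction $-K_M$ has degree $k+1+c_1(\K)$ on a line, which gives $f+1$, $k$ and $2$. Note also that any subset of the equations which generates $\K$ defines $M$ over a neighborhood of $y$, by Nakayama's lemma and properness.

Suppose $\K=\O(-1)^{k-f}$. Then $k-f$ of the equations generate $\K$, so $M$ is their complete intersection. The Koszul complex gives an exact sequence
$$0\to\O^{k-f}\to\O^{k+1}\to\psi_*\O_M(1)\to 0.$$
The surjection $\psi_*\O_M(1)\to\E$ so obtained has the natural map $\E\to\psi_*\O_M(1)$ as a left inverse, so it is an isomorphism. This is case (D).

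Suppose $\K=\Omega(1)$. No proper subspace of $H^0(T(-1))$ generates $T(-1)$, so \eqref{conormal} gives $N_{F/M}=\O(-1)\oplus\O^{n-k-1}$. Let $Z\subset Y$ be the subscheme defined by the entries of the presentation matrix. Near $[F]$ the Hilbert scheme of $Y\times\p^k$ is $Y$, and that of $M$ is $Z$. As $H^1(N_{F/M})=0$, the scheme $Z$ is smooth of dimension $n-k-1$ at $y$. Its inverse image $Z\times\p^k$ is a Cartier divisor on $M$, of degree $-1$ on the lines of $F$. We obtain a birational morphism $M\to Bl_ZY$, which is finite over a neighborhood of $y$ and hence an isomorphism there. This is case (B).

Suppose $\K=T(-2)$. Since $h^0(T(-1))=k+1$, we can choose $k+1$ equations generating $\K$. Let $Q$ be the cokernel of their matrix, so that $M=\p(Q)$ over $\operatorname{Spec}R$. The module $Q$ has rank one. The kernel of the matrix is reflexive of rank one, hence free, and we get a resolution
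\begin{equation}\label{res}
0\to R\to R^{k+1}\to R^{k+1}\to Q\to 0.
\end{equation}
We claim that $Q$ is free at every prime $\mathfrak p$ of height at most two. Otherwise the fibers over $V(\mathfrak p)$ have positive dimension. Since $M$ is irreducible, the general one is then a line. This fiber falls under case (D), so it has anticanonical degree $1$. But it specializes to a line of $F$, of anticanonical degree $2$. This proves the claim.

By \eqref{res} and the Auslander--Buchsbaum formula, the associated primes of $Q$ have height at most two. So $Q$ is torsion free, and it is isomorphic to an ideal $I$ of height at least two. By the claim $I$ has height at least three. Now \eqref{res} shows that $R/I$ is Gorenstein of codimension three, and theorem \ref{BE} applies. Finally $M=\p(I)$ is integral, so it is the blow-up of $I$. This is case (P).
\end{proof}

\begin{Corollary}\label{cor}
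Let $\psi:M\to Y$ be a linear elementary birational contraction whose center $Z$ has codimension $c\geq 3$. Then $Z$ is Gorenstein and $M=Bl_ZY$. If $c\geq 4$, then $Z$ is smooth. If $c=3$, then $\psi^{-1}(\Sing Z)$ has codimension at least $3$ in $M$, and $\Sing Z$ has codimension at least $7$ in $Y$.
\end{Corollary}

\begin{proof}
All the lines in the fibers are numerically equivalent, so they have anticanonical degree $c-1\geq 2$. Hence (D) does not occur over $Z$, and (P) occurs only if $c=3$.

The Pfaffian subscheme in (P) is Cohen--Macaulay and supported on $Z$. At its general points the fiber is a plane, so there its ideal is generated by a regular sequence of length three. The entries of the Koszul presentation generate this same ideal, which therefore defines a smooth scheme by the proof of case (B). So the Pfaffian subscheme is reduced and equals $Z$.

Let $\Sigma$ be the set of points of type (P); it contains $\Sing Z$. Suppose that $\psi^{-1}(\Sigma)$ has a component of codimension two. Over an open subset of its image it is a $\p^k$-bundle with $k\geq 4$. The restriction of its conormal bundle to a general fiber $F$ has rank two and has the same Chern classes as $N^*_{F/M}$. By \eqref{conormal} the Chern polynomial is $(1-2h)(1-h)^{-k-1}$. Thus $c_3=\frac{k-3}{3}\binom{k+2}{2}\neq 0$, which is absurd. Hence $\psi^{-1}(\Sigma)$ has codimension at least three. Its fibers have dimension at least four, and the last assertion follows.
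\end{proof}

\section{More preliminary results}

The first lemma is a numerical form of Barth's theorem. The argument is an adaptation of Hartshorne's \cite{Ha} and needs no smoothness.

\begin{Lemma}\label{barth}
Let $X\subset\p^n$ be a variety of dimension $r$ and codimension $c$, with $r\geq c+2$. Then every Cartier divisor on $X$ is numerically a rational multiple of the hyperplane class $H$.
\end{Lemma}

\begin{proof}
Let $\alpha$ be a $\mathbb Q$-Cartier divisor with $\alpha H^{r-1}=0$. We must show that $\alpha\equiv 0$. The cycle $\alpha\cap[X]$ has degree zero, so its self-intersection in $\p^n$ has degree zero. Refined intersection products commute with Chern classes (\cite{Fu}, chapters 6 and 8). Hence this self-intersection is represented on $X$ by
$$\alpha^2\cap([X]\cdot[X])=(\deg X)\,\alpha^2H^c\cap[X],$$
a class of dimension $r-c-2\geq 0$. Thus $\alpha^2H^{r-2}=0$, and the Hodge index theorem (\cite{Fu}, example 19.3.3) gives $\alpha\equiv 0$.
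\end{proof}

\begin{Lemma}\label{bundles}
Let $\G$ be a vector bundle on $\p^b$.
\begin{enumerate}
\item[(i)] If $\G$ is trivial on one line and $c_2(\G)=0$, then $\G$ is trivial.
\item[(ii)] If $b\geq 3$, $H^1(\G(-2))=0$, and the restriction of $\G$ to one plane is $T_{\p^2}(-1)\oplus\O^{b-2}$, then $\G\simeq T_{\p^b}(-1)$.
\end{enumerate}
\end{Lemma}

\begin{proof}
(i) We may assume $b\geq2$. By Horrocks' theorem a bundle splits if it splits on a plane (\cite{OSS}, I.2.3), so let $b=2$. Restriction to the line gives $H^0(\G(-1))=0$ and $H^0(\G^*(-3))=0$. By duality and Riemann--Roch, $h^0(\G)\geq\operatorname{rk}\G$. So the sections of $\G$ restrict isomorphically to those on the line. Their determinant is a nonzero section of $\det\G=\O$, and they trivialize $\G$.

(ii) Choose a flag $\p^2\subset\p^3\subset\cdots\subset\p^b$ starting with the given plane, and let $\G_j$ be the restriction to $\p^j$. We use the restriction sequences, together with the vanishing of intermediate cohomology in very positive and very negative twists. Write $H^i_*$ for the sum over all twists.

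The group $H^1(\G_2(t))$ vanishes for $t\neq-2$ and has dimension one for $t=-2$. Hence $H^1(\G_3(t))=0$ for $t\leq-3$. Suppose $H^1(\G_3(-2))\neq 0$. Then $H^1_*(\G_3)\to H^1_*(\G_2)$ is onto, so $H^2(\G_3(t-1))\to H^2(\G_3(t))$ is injective for all $t$. This gives $H^2_*(\G_3)=0$, and by induction $H^2_*(\G_j)=0$ for $j\geq 3$. It follows that $H^1(\G(-2))\to H^1(\G_3(-2))$ is onto, against the hypothesis.

So $H^1(\G_3(-2))=0$. Then $H^1_*(\G_3)=0$, and by induction $H^1_*(\G_j)=0$ for $j\geq 3$. The $b+1$ sections of $\G_2$ therefore lift to a map $\O^{b+1}\to\G$. It is surjective along the plane, hence outside a set of codimension at least three. Its kernel is reflexive of rank one, so it is $\O(-1)$. The cokernel of $\O(-1)\to\O^{b+1}$ has projective dimension at most one and is locally free in codimension two. It is thus reflexive, and so equal to $\G$. As $\G$ is locally free, we have obtained the Euler sequence.
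\end{proof}

\section{Varieties with two linear contractions onto projective spaces}

\begin{Theorem}\label{global}
Let $M\subset\p^a\times\p^b$, with $a,b\geq 1$, be a smooth variety of Picard number two. Suppose that both projections are surjective and linear; linearity holds for instance when $M$ is defined by bilinear equations. Up to exchanging the factors, $M$ is one of the following:
\begin{enumerate}
\item[(i)] the whole product, or a complete intersection of divisors of bidegree $(1,1)$;
\item[(ii)] the graph of a linear projection $\p^a\dashrightarrow\p^b$;
\item[(iii)] the variety $A(\mathbf x)\mathbf y=0$, where $b=2d\geq 4$ and $A(\mathbf x)$ is an alternating matrix of size $2d+1$ of linear forms on $\p^a$;
\item[(iv)] the graph of the quadro-quadric Cremona transformation defined by a Severi variety, with $a=b\in\{5,8,14,26\}$.
\end{enumerate}
\end{Theorem}

These are all known constructions, see for example \cite{ESB}, \cite{AR} and \cite{GN}. In (iii), $M$ is the zero locus of a section of the globally generated bundle $\O(1)\boxtimes\Omega(2)$, so it is smooth for general $A$ and any $a\geq 2d$.

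The proof is carried out in this section, except for one numerical case, which is left to the next. Let $\pi:M\to\p^a$ and $\pi':M\to\p^b$ be the projections, and let $H$, $H'$ be the pull-backs of the hyperplane classes. Each projection contracts a line, so $H$ and $H'$ are numerically independent. Let $N$ be the normal bundle of $M$ in the product.

Call $\pi'$ {\it determinantal} if case (D) of theorem \ref{local} holds at every point. There is then an exact sequence
\begin{equation}\label{S}
0\to\cS\to\O_{\p^b}^{a+1}\to\pi'_*\O_M(H)\to 0
\end{equation}
with $\cS$ locally free, and $M$ is the zero scheme of the corresponding regular section of $\O(1)\boxtimes\cS^*$. Setting $\G=\cS(1)$, we have
\begin{equation}\label{G}
N^*(H+H')=\pi'^*\G.
\end{equation}
The same definition applies to $\pi$. A projection which is not determinantal is an elementary birational contraction with center of codimension at least three, and corollary \ref{cor} applies to it.

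\begin{Lemma}\label{DD}
If both projections are determinantal, then we are in case {\rm (i)}.
\end{Lemma}

\begin{proof}
It is enough to show that $N^*(H+H')$ is trivial, for then $\cS$ is a sum of copies of $\O(-1)$. By \eqref{G} and its analogue for $\pi$, this bundle is a pull-back from each factor. In particular $\G$ is trivial on the image of a line contracted by $\pi$. This settles the case $b=1$, and by symmetry the case $a=1$.

Let $a,b\geq 2$. Then $\dim M\geq 3$, since the blow-up of $\p^2$ at a point has only one contraction onto $\p^2$. We have $c_2(\pi'^*\G)=\lambda H'^2=\lambda'H^2$ for some integers $\lambda,\lambda'$. If $\lambda\neq 0$, intersecting with an ample class shows that $\lambda'/\lambda=t^2$ for a real number $t>0$. Then $(H'-tH)(H'+tH)=0$ with $H'+tH$ ample. The Hodge index theorem gives $H'\equiv tH$, a contradiction. So $\lambda=0$ and lemma \ref{bundles} (i) applies.
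\end{proof}

\begin{Lemma}\label{DB}
If $\pi'$ is determinantal and $\pi$ is not, then we are in case {\rm (ii)} or {\rm (iii)}.
\end{Lemma}

\begin{proof}
Here $M=Bl_X\p^a$ with $c=\codim X\geq 3$, and $H'=dH-E$ for some $d\geq 1$. A general nontrivial fiber of $\pi$ is a linear space $\Lambda=\p^{c-1}\subset\p^b$. By case (B) of theorem \ref{local} there is an exact sequence
\begin{equation}\label{fiber}
0\to\O_\Lambda^{b-c+1}\to\G_{|\Lambda}\to\Omega_\Lambda(2)\to 0.
\end{equation}
Identifying classes on $\p^b$ with numbers, we get $c_1(\G)=c-2$ and $2\ch_2(\G)=c-4$.

A general plane of $\p^a$ misses $X$. Near it $M$ is the graph of a morphism, so on this plane $H'=dH$ and $N=\pi'^*T_{\p^b}$. By \eqref{G}, the class of $\pi'^*\G$ on the plane is $(b+1)[\O(1)]-[\O(d+1)]$. Comparing the two computations gives
$$d(c-2)=b-d,\qquad d^2(c-4)=b+1-(d+1)^2.$$
Hence $b=d(c-1)$ and $(c-3)d(d-1)=0$. If $d=1$ we are in case (ii).

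Otherwise $c=3$ and $b=2d\geq 4$. The sequence \eqref{fiber} splits, because $H^1(T_{\p^2}(-2))=0$. Moreover, by \eqref{S}, the group $H^1(\G(-2))$ is a quotient of $H^0(M,\O_M(H-H'))$, which vanishes since $d\geq2$. Lemma \ref{bundles} (ii) gives $\cS^*=\Omega(2)$. A section of $\O(1)\boxtimes\Omega(2)$ is an alternating matrix $A(\mathbf x)$ of linear forms, and its zero scheme is $A(\mathbf x)\mathbf y=0$.
\end{proof}

From now on neither projection is determinantal. Then $a=b=n$ and $M=Bl_X\p^n=Bl_{X'}\p^n$, where $X$ and $X'$ are Gorenstein of codimensions $c,c'\geq 3$. We have
$$H'=dH-E,\qquad H=d'H'-E',\qquad d,d'\geq 2.$$
Computing $-K_M$ on a line contracted by either projection gives
\begin{equation}\label{num}
n+1=d(c-1)+c'-1=d'(c'-1)+c-1.
\end{equation}
In particular $(d-1)(c-1)=(d'-1)(c'-1)$, and $r=\dim X$ satisfies
\begin{equation}\label{r}
r-c=(d-2)(c-1)+c'-4.
\end{equation}

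For a $\mathbb Q$-Cartier divisor $\alpha$ on $X$, write $E\alpha$ for the class of $\pi^*\alpha\cap[E]$ in $M$. Put $\nu=K_X+(n+1)H$. Over the smooth locus of $X$, the cokernel of $T_M\to\pi^*T_{\p^n}$ is the bundle $\pi^*N_{X/\p^n}/\O_E(E)$ on $E$. Grothendieck--Riemann--Roch gives
\begin{equation}\label{ch}
2\ch_2(T_M)=(n+1)H^2+(c+1)E^2-2E\nu.
\end{equation}
This holds on all of $M$, because $\pi^{-1}(\Sing X)$ has codimension at least three by corollary \ref{cor}. There is a symmetric formula for $X'$.

\begin{Lemma}\label{BB}
Either $d=d'=2$, or $n=7$ and $d=d'=c=c'=3$.
\end{Lemma}

\begin{proof}
Suppose first that $r\geq c+2$. By lemma \ref{barth}, $\nu\equiv\lambda H$ with $\lambda\in\mathbb Q$. Then \eqref{ch} gives a numerical equivalence
$$2\ch_2(T_M)\equiv uH^2+vHH'+wH'^2,\qquad v=2\lambda-2d(c+1).$$
We evaluate \eqref{ch} on a plane in a general fiber of $E\to X$, and its symmetric formula on a plane in a general fiber of $E'\to X'$. This gives $w=c+1$ and $u=c'+1$. On a general plane of the first $\p^n$ we get $u+vd+wd^2=n+1$. By \eqref{num} this means
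$$v=-(d-1)(c-1)-2d-\frac 2d.$$
A general plane of the second $\p^n$ gives the same expression with $c',d'$ in place of $c,d$. Hence $d+1/d=d'+1/d'$, that is, $d=d'$.

The two values of $v$ show that $2\lambda+2/d$ is an integer. So $(2/d)H$ is numerically equivalent to a Cartier divisor on $X$. If $q$ is the denominator of $2/d$, then $q^r$ divides $\deg X$. On the other hand $d^c-\deg X=H^{n-c}H'^c>0$, so $q^r<d^c$. If $d$ is odd this is false, since $q=d$ and $r>c$. If $d\geq 4$ is even it is false too, since $q^2\geq d$ and $r\geq 2c$ by \eqref{r}. Therefore $d=d'=2$.

The same argument applies if $\dim X'\geq c'+2$. In the remaining case \eqref{r} and its analogue give
$$(d-2)(c-1)+c'\leq 5,\qquad(d'-2)(c'-1)+c\leq 5.$$
If $d\geq 3$, this forces $d=c=c'=3$, and then $d'=3$ and $n=7$ by \eqref{num}. The case $d'\geq 3$ is symmetric.
\end{proof}

\begin{proof}[Proof of theorem \ref{global}]
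By lemmas \ref{DD} and \ref{DB} we may assume that neither projection is determinantal. The second alternative of lemma \ref{BB} is excluded by proposition \ref{seven} below. So $d=d'=2$, and \eqref{num} gives $n=3c-4$. By corollary \ref{cor}, $X$ is smooth, both when $c\geq 4$ and when $c=3$, $n=5$. Theorem \ref{severi} now gives case (iv).
\end{proof}

By proposition 1.4 of \cite{AR}, the contraction attached to a special Cremona transformation is a smooth blow-up exactly when the inverse is also special. We can now list these cases.

\begin{Corollary}\label{bispecial}
A special Cremona transformation with special inverse is one of the following: a determinantal transformation of type $(n,n)$ of $\p^n$, with $n=3,4,5$; the quadro-cubic transformation of $\p^4$ defined by an elliptic normal quintic, or its inverse; one of the four transformations defined by Severi varieties.
\end{Corollary}

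\begin{proof}
The graph is the projectivization of the ideal sheaf of either base locus. So theorem \ref{global} applies with $a=b=n$, and neither projection has jumping fibers.

In case (i) the fibers are the kernels of an $n\times(n+1)$ matrix of linear forms. Its rank drops by two in codimension at most $6$, so $n\leq 5$. For $n\leq 2$ the Picard number is not two.

In case (iii) the matrix $A(\mathbf x)$ has corank at least five in codimension at most $10$, so $n=2d\leq 8$. The fibers of $\pi'$ jump where the map $\O^{n+1}\to\Omega(2)$ drops rank by two. The Thom--Porteous class of this locus is the $3\times 3$ determinant $\det(c_{2+j-i}(\Omega(2)))$. The Chern classes $(c_1,\ldots,c_4)$ are $(5,11,13,9)$ for $n=6$ and $(7,22,40,46)$ for $n=8$. The determinants are $196$ and $1170$, so the locus is not empty. Hence $n=4$.
\end{proof}

\section{Cubo-cubic transformations of $\p^7$}

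Staglian\`o \cite{St} proved that $\p^7$ has no special cubo-cubic transformation. Our base loci may be singular, so we need a separate argument. It compares the two expressions for $\ch_2(T_M)$ and ends, in the spirit of \cite{St}, with adjunction theory.

We use two facts, for which see \cite{BS}. Let $H$ be very ample.
\begin{enumerate}
\item[(a)] A smooth surface $(S,H)$ of sectional genus one is a del Pezzo surface with $H=-K_S$ or an elliptic scroll. Hence $(K_S+H)^2$ is $0$ or $-H^2$.
\item[(b)] Let $(T,H)$ be a smooth threefold having a smooth hyperplane section with $p_g>0$. Either $T$ is a scroll over a surface, and then $(K_T+2H)^3=0$, or $T$ is the blow-up $\sigma:T\to T_0$ of $k\geq 0$ points of a smooth threefold and $K_T+H=\sigma^*L+E_1+\cdots+E_k$ with $L$ nef.
\end{enumerate}

\begin{Proposition}\label{seven}
The case $n=7$, $d=d'=c=c'=3$ of lemma \ref{BB} does not occur.
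\end{Proposition}

In this case $X$ and $X'$ are Gorenstein fourfolds with at most isolated singularities, by corollary \ref{cor}. Let $\delta$ and $\delta'$ be their degrees, and put
$$\alpha=K_X+\tfrac43H,\qquad\alpha'=K_{X'}+\tfrac43H',\qquad x=\alpha H^3,\qquad x'=\alpha'H'^3.$$
Formula \eqref{ch} becomes $2\ch_2(T_M)=4H^2-\frac{32}3HH'+4H'^2-2E\alpha$. Comparing with the symmetric formula, we obtain a class
$$\gamma=E\alpha=E'\alpha'.$$
Let $s_i=\pi_*(H'^{i+2}\cap[E])$, a class of codimension $i$ on $X$. On the smooth locus $\sum s_i$ is the inverse of the total Chern class of $N_{X/\p^7}(-3)$. In particular $s_1=\frac73H-\alpha$.

\begin{Lemma}\label{numbers}
We have $\delta=\delta'\in\{9,12\}$ and $x=x'=\frac{13}3\delta-54$. Moreover
$$\alpha^2H^2=\tfrac43x,\quad\alpha^3H=-\tfrac{20}9x,\quad H^2s_2=72-3\delta,\quad\alpha Hs_2=0,\quad\alpha^2s_2=16x.$$
\end{Lemma}

\begin{proof}
For $j=0,\ldots,7$, the numbers $H^jH'^{7-j}$ are $1,3,9,27-\delta',27-\delta,9,3,1$. Since $E=3H-H'$, we get
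$$H^3s_1=54-3\delta+\delta',\qquad H^2s_2=72-3\delta',\qquad Hs_3=24.$$
The first equality and its symmetric one give
\begin{equation}\label{x}
x=\tfrac{16}3\delta-\delta'-54,\qquad x'=\tfrac{16}3\delta'-\delta-54.
\end{equation}

Now we compute $\gamma HH'^4$, $\gamma H^2H'^3$, $\gamma^2HH'^2$ and $\gamma^2H'^3$, first on $E$ and then on $E'$. The class $\gamma^2$ is represented by $\alpha^2(3H-H')$ on $E$ and by $\alpha'^2(3H'-H)$ on $E'$. Also $\pi'_*(H^j\cap[E'])$ is zero for $j\leq 1$ and equals $[X']$ for $j=2$. The four numbers thus give
\begin{equation}\label{four}
\begin{aligned}
\alpha Hs_2&=0,&\qquad 3\alpha^2H^2-\alpha^2Hs_1&=-\alpha'^2H'^2,\\
\alpha H^2s_1&=x',& 3\alpha^2Hs_1-\alpha^2s_2&=0.
\end{aligned}
\end{equation}
Substituting $s_1=\frac73H-\alpha$ and using the symmetric relations, we find
\begin{equation}\label{al}
\alpha^2H^2=\tfrac73x-x',\qquad\alpha^3H=-\tfrac59x-\tfrac53x',\qquad\alpha^2s_2=18x-2x'.
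\end{equation}

A general hyperplane section $T\subset\p^6$ of $X$ is smooth. The self-intersection formula $\delta^2=c_3(N_{T/\p^6})$ reads
$$\delta^2=H(27H^3-9H^2s_1+3Hs_1^2-s_1^3)+H(2s_1-3H)s_2-Hs_3.$$
By \eqref{four}, \eqref{al} and \eqref{x}, the right hand side equals
$$\tfrac{260}{27}\delta+\tfrac{13}9x+\tfrac73x'+96-5\delta'=15\delta+6\delta'-108.$$
Symmetrically $\delta'^2=15\delta'+6\delta-108$. Subtracting, either $\delta=\delta'$ or $\delta+\delta'=9$. The second case gives $\delta^2-9\delta+54=0$, which has no real root. The first gives $(\delta-9)(\delta-12)=0$. The remaining formulas follow by setting $x=x'$.
\end{proof}

\begin{proof}[Proof of proposition \ref{seven}]
Let $S\subset T\subset X$ be general linear sections of dimensions two and three. If $\delta=9$, then $x=-15$. On $S$ the divisor $K_S+H=\alpha+\frac53H$ then has degree $0$ and self-intersection $-45$, contradicting (a).

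So $\delta=12$ and $x=-2$. For $G=K_X+2H=\alpha+\frac23H$, lemma \ref{numbers} gives
\begin{equation}\label{last}
GH^3=6,\qquad G^2H^2=0,\qquad G^3H=0,\qquad G^2s_2=-16.
\end{equation}
We show that $|G|$ contains a base point free pencil, which contradicts the last equality.

On $S$ we have $K_S=G$ and $c_1(N_{S/\p^5})=6H+G$. Also $s_1=3H-G$, so on $S$
$$c_2(N_{S/\p^5})=27H^2-6Hs_1+s_1^2-s_2=324-180+72-36=180.$$
Therefore $c_2(S)=15H^2-6H(6H+G)+(6H+G)^2-180=36$. Noether's formula gives $\chi(\O_S)=3$, so $p_g(S)>0$.

On $T$ we have $G=K_T+H$ and $(K_T+2H)^3=30$. Thus the second alternative of (b) holds, and $0=(K_T+H)^3=L^3+k$. Hence $k=0$ and $G_{|T}$ is nef. By \eqref{last} and the base point free theorem, $G_{|T}=q^*A$, where $q:T\to C$ is a fibration onto a smooth curve and $A$ is ample on $C$. The general fiber of $q$ is an anticanonically embedded del Pezzo surface, of degree at least three. Since $GH^3=6$, we get $\deg A\leq 2$. By relative Kodaira vanishing $R^iq_*\O_T=0$ for $i>0$, so
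$$3=\chi(K_S)=\chi(K_T+H)-\chi(K_T)=\deg A+2-2g(C).$$
It follows that $C=\p^1$ and $\deg A=1$. So $|G_{|T}|$ is a base point free pencil.

Finally $H^1(X,\omega_X(1))=0$. Indeed, Grauert--Riemenschneider vanishing applies to the direct image of the canonical sheaf of a resolution, and this is a subsheaf of $\omega_X$ of finite colength. The pencil therefore lifts to $X$. Its base locus on $X$ misses the ample divisor $T$, so it is finite. Being defined by two equations on a fourfold, it is empty.
\end{proof}

\end{document}
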